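\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Beyond the square-root barrier]{Vertical arithmetic progressions and divisor sums beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11M06, Secondary: 11L07, 11N37}

\begin{abstract}
We evaluate, with a power saving, the mean of $\zeta^2AB$ over any vertical arithmetic progression on the critical line, for Dirichlet polynomials $A,B$ with arbitrary coefficients and total length $T^{1+\delta}$. This requires counting products of size $x$ with an error smaller than $\sqrt x$. The same estimate gives asymptotic formulas for divisor sums in all intervals of length $x^{1/2-\delta}$. The main ingredient is a power saving for $\sum_{n\sim N}d(n)d(n+h)e(f(n))$, where $f$ is a monomial phase that may be as large as any power of $N$.
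\end{abstract}
\maketitle

\section{Introduction}
Fix real numbers $\alpha>0$ and $\beta$. Li and Radziwi\l\l\ \cite{LR} evaluated the mean of $|\zeta B|^2$ at the points $\frac12+i(\alpha\ell+\beta)$, $T\le\ell\le2T$, for Dirichlet polynomials $B$ of length at most $T^{1/2-\eps}$. By Poisson summation, the discrete mean of a series $\sum c(n)n^{-s}$ is governed by oscillating sums of $c(n)/\sqrt n$ over intervals of length $x/T$ around $x=e^{2\pi k/\alpha}$. These are trivially small when $T^\eps<x<T^{2-\eps}$. For larger $x$ one has to count the coefficients with an error below $\sqrt x$, whereas integration along the critical line gives only $x^{1/2+\eps}$, even on the Lindel\"of hypothesis. This square-root barrier raises three questions.
\begin{enumerate}
\item Can discrete moments be evaluated when the twist is long enough to meet the barrier?
\item What can be said about $d_4(n)$, and similar convolutions, in intervals shorter than $\sqrt x$ by a power of $x$?
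\item Does $d(n)d(n+h)$ correlate with phases that oscillate faster than the integers are spaced?
\end{enumerate}
Our answer to the third question is the key to the other two. Throughout, $a(n)$ and $b(n)$ are arbitrary complex numbers that are $O_\eps(n^\eps)$ for every $\eps>0$. We write $e(x)=e^{2\pi ix}$ and $\hat\phi(\xi)=\int\phi(u)e(-u\xi)\,du$.

\subsection{Mean value estimates}
Let $\eta>0$ be the small absolute constant of Proposition \ref{prop:fourier} below. For fixed $0<\vartheta\le\eta$ put
\begin{equation}\label{eq:AB}
A(s)=\sum_{k\le T^{\eta}}\frac{a(k)}{k^s},\qquad
B(s)=\sum_{m\le T^{1-\vartheta}}\frac{b(m)}{m^s},\qquad
\zeta(s)^2A(s)B(s)=\sum_{n}\frac{c(n)}{n^s}.
\end{equation}
Let $x_k=e^{2\pi k/\alpha}$, and let $n_k$ be an integer nearest to $x_k$.

\begin{theorem}\label{thm:moment}
Let $\phi$ be smooth and supported in $[1,2]$. Then
\[
\sum_\ell(\zeta^2AB)(\tfrac12+i(\alpha\ell+\beta))\,\phi\Big(\frac\ell T\Big)
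=T\!\!\sum_{k:\,1\le x_k\le\sqrt T}\frac{c(n_k)}{n_k^{1/2+i\beta}}\,
\hat\phi\Big(\frac{\alpha T}{2\pi}\log\frac{n_k}{x_k}\Big)+O(T^{1-\vartheta/4+\eps}).
\]
If no $x_k$ with $k\ge1$ is an integer, for instance if $\alpha=1$, this is $a(1)b(1)\hat\phi(0)T+o(T)$.
\end{theorem}

Moments of this shape are the cross terms produced by the two-piece mollifier of Michel and VanderKam \cite{MV}. Voronoi summation alone handles a twist of length $T^{1/2-\eps}$. Mean value theorems, which here play the part of the double large sieve \cite{BI}, bound the error only by $T^{1+\eps}$. In Theorem \ref{thm:moment} the twist has length $T^{1+\eta-\vartheta}$, which may exceed the number of points in the sum.

\subsection{Divisor sums in short intervals}
Let $\Delta(y)$ and $\Delta_4(y)$ be the error terms in the usual asymptotic formulas for $\sum_{n\le y}d(n)$ and $\sum_{n\le y}d_4(n)$.

\begin{theorem}\label{thm:short}
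Fix $0<\delta\le\eta/100$ and let $x^{1/2-\delta}\le H\le x^{1/2}$. Then
\[
\sum_{k\le x^{\eta/3}}\ \sum_{m\le x^{1/2-40\delta}}a(k)b(m)
\Big(\Delta\Big(\frac{x+H}{km}\Big)-\Delta\Big(\frac x{km}\Big)\Big)\ll Hx^{-2\delta+\eps}.
\]
\end{theorem}

This is an asymptotic formula for $a*b*d$ in every interval $(x,x+H]$. For small $\delta$ the moduli $km$ are larger than $\sqrt x$, and the interval is shorter than $\sqrt x$, both by a power of $x$.

The exponent in the bound $\Delta_4(x)\ll x^{1/2+\eps}$ of Hardy and Littlewood (see \cite[Chapter 12]{Ti}) has, to our knowledge, never been lowered. Garaev, Luca and Nowak \cite{GLN} found the mean of $d_4$ on $(x,x+H]$ when $H/(\sqrt x\log x)\to\infty$. We obtain the following.

\begin{theorem}\label{thm:d4}
With $\delta$ and $H$ as in Theorem \ref{thm:short},
\[
\sum_{x^{100\delta}\le k\le x^{\eta/3}}\Big|\Delta_4\Big(\frac{x+H}k\Big)-\Delta_4\Big(\frac xk\Big)\Big|\ll Hx^{-\delta}.
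\]
\end{theorem}

\begin{corollary}\label{cor}
With the same $\delta$ and $H$, for $x\ge x_0(\delta)$ and with an absolute implied constant,
\[
\sum_{x<n\le x+H}d_4(n)=\Big(\frac16+O\big(\delta^4\log^4(1/\delta)\big)\Big)H\log^3x.
\]
\end{corollary}

The method has limits. It needs a factor of moderate size, so products of four large primes escape it. We therefore obtain neither $\Delta_4(x)\ll x^{1/2-\delta}$ nor a true asymptotic in Corollary \ref{cor} for fixed $\delta$. We also do not lengthen the twist in the moment $|\zeta B|^2$ of \cite{LR}, and we claim no new proportion of non-vanishing. The constant $\eta$ is effective but very small.

\subsection{Twisted additive divisor sums}
Fix a real number $\sigma$ with $2\sigma\notin\{1,2,3,\dots\}$. Put $f(u)=u^\sigma/\sigma$ if $\sigma\ne0$, and $f(u)=\log u$ if $\sigma=0$.

\begin{theorem}\label{thm:shift}
Fix an integer $h$ and $C\ge1$. There is $\delta>0$ such that, for $N^{1/C}\le|X|\le N^C$,
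\[
\sum_{N<n\le2N}d(n)d(n+h)\,e(Xf(n/N))\ll N^{1-\delta}.
\]
\end{theorem}

This covers $n^{it}$ with $t$ any power of $N$, and $e(n^\sigma)$ with $\sigma$ arbitrarily large. Spectral methods lose a power of $X$ and, as far as we know, give nothing once $|X|\ge N$. Sizes close to $N$ are exactly what Theorems \ref{thm:moment}--\ref{thm:d4} need. For periodic twists of $d(n)d(n+h)$ see Grimmelt and Merikoski \cite{GM}, and for nonlinear twists of a single Hecke eigenvalue see Lin and Qi \cite{LQ}.

\subsection{Technical propositions}
By a \emph{weight} we mean a smooth function, supported in a fixed compact subset of $(0,\infty)^j$, each of whose derivatives is $O(1)$. It may depend on the other parameters. Theorems \ref{thm:moment}--\ref{thm:d4} come from the following estimate.

\begin{prop}\label{prop:fourier}
There is an absolute constant $0<\eta<1/100$ such that, for $A,B$ as in \eqref{eq:AB}, any weight $\phi$, and all $x\ge\sqrt T$,
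\[
\cI(x):=\frac1T\int(\zeta^2AB)(\tfrac12+it)\,x^{it}\phi\Big(\frac tT\Big)dt\ll T^{-\vartheta/4+\eps}.
\]
\end{prop}

We remove $b$ by Cauchy's inequality and keep the short factor $A$ inside the square. This use of a short factor is familiar from the theory of multiplicative functions; compare \cite[Theorem 2]{MR}, which treats intervals a little longer than $\sqrt x$. In the critical range we arrive at a uniform version of Theorem \ref{thm:shift}.

\begin{prop}\label{prop:det}
Fix $\sigma$ as above and $C\ge1$. There is $0<\delta<1$ with the following property. Let $p,q,h$ be integers with $1\le p,q\le N^\delta$ and $|h|\le N^\delta$, and let $N^{1/C}\le|X|\le N^C$. Let $g$ be supported in a fixed compact subset of $(0,\infty)$, with $g^{(j)}\ll_jN^{j\delta}$ for $j\ge0$. Then
\[
\sum_{pn-qn'=h}d(n)d(n')\,g(n/N)\,e(Xf(n/N))\ll N^{1-\delta}.
\]
\end{prop}

This is a sum over integer matrices of determinant $h$. We make it bilinear by factoring the matrices, an idea used by Bourgain and Kontorovich \cite{BK} and by Bourgain and Dyatlov \cite{BD}. The resulting form has too few terms for the double large sieve, so we use the next result instead. Call a complex measure $\mu$ on $[0,1]^2$ \emph{$\lambda$-spread} if $|\mu|(Q)\ll\operatorname{area}(Q)$ for all axis-parallel squares $Q$ of side at least $\lambda$.

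\begin{prop}\label{prop:bil}
For each $0<\kappa<1$ there are $n\ge1$ and $\delta>0$ with the following property. Let $\psi(u,v)$ be real and smooth on $[0,1]^2\times[0,1]^2$, with each derivative $O(1)$, and suppose that
$|\det(\partial_{u_1}^i\partial_{v_1}^j\psi)_{1\le i,j\le n}|\gg1$.
If $X\ge2$ and $\mu,\nu$ are $X^{-\kappa}$-spread, then
\[
\iint e(X\psi(u,v))\,d\mu(u)\,d\nu(v)\ll X^{-\delta}.
\]
\end{prop}

The proof adapts Vinogradov's method to real points. For related mean value theorems see \cite{BDG,CHLMRY}. Lewko \cite{Le} has recently used the Vinogradov system in a similar spirit over finite fields.

Section 2 contains the proof of Theorem \ref{thm:moment}, and Section 3 those of Theorems \ref{thm:short} and \ref{thm:d4}. The three propositions are proved in Sections 4, 5 and 6, each using the next. Theorem \ref{thm:shift} is obtained in Section 5.

We write $n\sim N$ for $N\le n<2N$. We fix a smooth non-increasing function $V$ on $(0,\infty)$ with $V(u)+V(1/u)=1$ and $V(u)=0$ for $u\ge2$.

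\section{Proof of Theorem \ref{thm:moment}}
Mellin inversion and the functional equation give, for $t\asymp T$,
\begin{equation}\label{eq:afe}
\zeta(\tfrac12+it)^2=\sum_n\frac{d(n)}{n^{1/2+it}}V\Big(\frac n{T^3}\Big)+O(T^{-200}).
\end{equation}
So we may replace $\zeta^2AB$ by a Dirichlet polynomial of length at most $T^5$, with coefficients $c^*(n)\ll n^\eps$ that equal $c(n)$ for $n\le T$. By Poisson summation the sum in the theorem is $T\sum_{k\in\mathbb Z}S_k+O(1)$, where
\[
S_k=\sum_n\frac{c^*(n)}{n^{1/2+i\beta}}\,\hat\phi\Big(\frac{\alpha T}{2\pi}\log\frac n{x_k}\Big).
\]
The terms with $k<0$ or $x_k>T^6$ are negligible. If $1\le x_k\le\sqrt T$, every $n\ne n_k$ has $|\log(n/x_k)|\gg T^{-1/2}$, so only $n=n_k$ contributes. This gives the main term.

For the remaining $O(\log T)$ values of $k$ we have $S_k=\alpha^{-1}x_k^{-i\beta}\cI(x_k)+O(T^{-100})$, where $\cI$ is formed with the weight $u\mapsto\phi((u-\beta/T)/\alpha)$. Proposition \ref{prop:fourier} now gives the error term.

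Finally, the $k$th summand of the main term is $O(x_k^{-1/4})$, and it tends to zero as $T\to\infty$ unless $x_k$ is an integer. Dominated convergence gives the last assertion. It applies to $\alpha=1$ because $e^\pi$ is transcendental. \qed

\section{Proof of Theorems \ref{thm:short} and \ref{thm:d4}}
We use the bound of Deshouillers and Iwaniec \cite{DI}
\begin{equation}\label{eq:DI}
\int_{-T}^T|\zeta(\tfrac12+it)|^4\Big|\sum_{k\le T^{1/5}}a_kk^{it}\Big|^2dt\ll T^{1+\eps}\sum|a_k|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:short}]
Let $A,B$ be the Dirichlet polynomials formed from the two sums in the theorem, and put $c=a*b*d$ and $Y=Hx^{-2\delta}$. Take $g$ equal to $1$ on $[x,x+H]$ and supported in $[x-Y,x+H+Y]$, with $g^{(j)}\ll Y^{-j}$. Replacing the sharp cutoff by $g$ changes both $\sum c(n)$ and its main term by $O(Yx^\eps)$. After Mellin inversion, the pole at $s=1$ gives the main term, and it remains to bound
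\[
\int(\zeta^2AB)(\tfrac12+it)\int g(u)u^{-1/2+it}\,du\,dt.
\]
The inner integral is $O(Hx^{-1/2})$, and it is negligible for $|t|>x^{1/2+4\delta}$.

The range $|t|\ll x^{1/2-4\delta}$ contributes $O(Hx^{-4\delta+\eps})$, by Cauchy's inequality, \eqref{eq:DI} and the mean value theorem for $B$. Split the rest smoothly into ranges $|t|\asymp T$ with $x^{1/2-4\delta}\le T\le x^{1/2+4\delta}$. By conjugation we may suppose that $t>0$. The lengths of $A$ and $B$ are at most $T^\eta$ and $T^{1-72\delta}$, and $T\ge x^{2/5}$. By Proposition \ref{prop:fourier} each range contributes
\[
T\int g(u)u^{-1/2}\cI(u)\,du\ll Hx^{4\delta}T^{-18\delta+\eps}\ll Hx^{-3\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:d4}]
Write the main term for $\sum_{l\le y}d_4(l)$ as $\int_0^yP(\log u)\,du$, with $P$ a cubic polynomial. We have $d_4(l)=2\sum_{mn=l}d(m)d(n)V(m^2/l)$. If $y<l\le y+Y$ with $1\le Y\le y$, then $V(m^2/l)=V(m^2/y)+O(Y/y)$. Hence
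\[
\Delta_4(y+Y)-\Delta_4(y)=Y\rho(y)+2\sum_md(m)V\Big(\frac{m^2}y\Big)\Big(\Delta\Big(\frac{y+Y}m\Big)-\Delta\Big(\frac ym\Big)\Big)+O(Y^2y^{\eps-1}),
\]
where $\rho(y)$ does not depend on $Y$. Taking $Y=y^{7/8}$ and using the elementary bounds $\Delta(u)\ll u^{1/2}$ and $\Delta_4(u)\ll u^{3/4+\eps}$, we find that $\rho(y)\ll y^{-1/8+\eps}$.

Now take $y=x/k$ and $Y=H/k$, and sum over $k$ with signs $a(k)$ chosen to remove the absolute values. Only $m\le(2x/k)^{1/2}\le x^{1/2-40\delta}$ occur. Mellin inversion on the line $\operatorname{Re}s=1/\log x$ separates the variables in $V(m^2k/x)$ at the cost of a factor $O(\log x)$. Theorem \ref{thm:short} completes the proof.
\end{proof}

\begin{proof}[Proof of the Corollary]
Shiu's theorem \cite{Sh} applies to multiplicative $F\ge0$ with $F(p^j)\le O(1)^j$ and $F(n)\ll n^\eps$. For $x^{1/3}\le H\le x$ it states that
\[
\sum_{x<n\le x+H}F(n)\ll\frac H{\log x}\exp\Big(\sum_{p\le2x}\frac{F(p)}p\Big).
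\]
In particular we may assume that $\delta$ is small. Put $R=\lceil15\log(1/\delta)\rceil$, and let $\omega(n)$ count the prime divisors of $n$ in $(x^{100\delta},x^{\eta/12R}]$. Bonferroni's inequalities give
\[
1=\sum_{1\le j<R}(-1)^{j-1}\binom{\omega(n)}j+O\big(\mathbf 1_{\omega(n)=0}+3^{-R}4^{\omega(n)}\big).
\]
Multiply by $d_4(n)$ and average over $(x,x+H]$. By Shiu's theorem the error contributes $\ll((R\delta)^4+3^{-R}\delta^{-12})\log^3x\ll(R\delta)^4\log^3x$.

For squarefree $r$ we have $\sum_{r\mid n}d_4(n)n^{-s}=\zeta(s)^4\prod_{p\mid r}(1-(1-p^{-s})^4)$. So the sum over $j$, multiplied by $d_4(n)$, equals $(a*d_4)(n)$ for some $a(k)\ll_R1$ supported in $[x^{100\delta},x^{\eta/3}]$. Theorem \ref{thm:d4} gives
\[
\frac1H\sum_{x<n\le x+H}d_4(n)=\sum_k\frac{a(k)}kP\Big(\log\frac xk\Big)+O\big((R\delta)^4\log^3x\big).
\]
The same formula holds for $H=x^{7/8}$, by the elementary bound for $\Delta_4$. In that case the left side is $(\frac16+o(1))\log^3x$, which evaluates the sum over $k$.
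\end{proof}

\section{Proof of the technical Proposition \ref{prop:fourier}}
We use stationary phase in the following form (see \cite[\S7.7]{Ho}). Let $w(z,v)$ be a weight. Let $\psi(z,v)$ be real, with bounded derivatives and $|\psi_{vv}|\gg1$ on a fixed box containing the support of $w$. Suppose that $\psi_v$ vanishes at $v_0(z)$ in this box. Then for $Y\ge1$,
\begin{equation}\label{eq:sp}
\int w(z,v)e(Y\psi(z,v))\,dv=Y^{-1/2}w_1(z)\,e\big(Y\psi(z,v_0(z))\big),
\end{equation}
where $w_1$ is a weight.

We also need a majorant for sums over the integers. For an integer $1\le J\le L/2$, the kernel
\[
F_J(y)=\Big(\frac{\sin\pi Jy}{J\sin\pi y}\Big)^2=\frac1J\sum_{|j|<J}\Big(1-\frac{|j|}J\Big)e(jy)
\]
is $\gg1$ within distance $1/L$ of $\mathbb Z$. Sobolev's inequality on the intervals $|y-m|\le1/L$ therefore gives, for smooth compactly supported $G$,
\begin{equation}\label{eq:sample}
\sum_{m\in\mathbb Z}|G(m)|^2\ll L\int\big(|G(y)|^2+|G'(y)/L|^2\big)F_J(y)\,dy.
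\end{equation}

\subsection{Banded matrices}
Let $L\to\infty$ and $H=o(K)$. Call a matrix \emph{banded with parameters $(K,H,L)$} if
\[
\cK(m,m')=(HL)^{-1/2}w(u,s)\,e\big(HL\,\psi(u,s)\big),\qquad u=\frac{m'}K,\quad s=\pm\frac{m-m'}H,
\]
where $w$ is a weight and $\psi=cu^as^b+o(1)$ is real. Here $a\in\mathbb R$ and $0<b<1$ are fixed, $|c|\asymp1$, and $o(1)$ is a smooth function all of whose derivatives tend to zero uniformly. Only its values near the support of $w$ matter, so it may be cut off elsewhere. The large sieve bounds the $\ell^2$ operator norm of $\cK$ by $O(1)$. Repeated differencing does better.

\begin{lemma}\label{lem:band}
Fix an integer $k\ge1$. If $H\le L^{k/2}$, then $\|\cK\|\ll L^{-2^{-k-1}}$.
\end{lemma}

\begin{proof}
Each row and column has $O(H)$ non-zero entries, so $\|\cK\|\ll(H/L)^{1/2}$. This settles the case $H\le L^{1/2}$, and in particular $k=1$. We now assume $H>L^{1/2}$ and use induction on $k$. We treat the plus sign, the other being the same.

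Let $v$ be a unit vector, $G(y)=\sum_mv_m\cK(m,y)$ and $J=\lfloor L^{1/2}\rfloor$. The function $G'/L$ has the same form as $G$, with another weight. By \eqref{eq:sample}, it suffices to show that the matrices
\[
\cK_j(m,m')=L\int\cK(m,y)\overline{\cK(m',y)}\,e(jy)\,dy
\]
have norm $O(1)$ for $j=0$, and norm $O(L^{-2^{-k}})$ for $0<|j|<J$.

Put $y=m'-Hs$, $u=m'/K$, $\tilde u=u-sH/K$ and $z=(m-m')/H$. Since $e(jm')=1$,
\[
\cK_j(m,m')=\int w(\tilde u,s+z)\overline{w(\tilde u,s)}\,e(HLz\psi_1-jHs)\,ds,\qquad
\psi_1=\int_0^1\psi_s(\tilde u,s+\theta z)\,d\theta.
\]
On the support of the integrand $\partial_s\psi_1$ has constant sign and size $\asymp1$. For $j=0$, integration by parts gives $\cK_0(m,m')\ll(1+L|m-m'|)^{-2}$, which is enough.

For $j\ne0$ put $s'=Lz/j$, so that the phase is $jH(s'\psi_1-s)$. Unless $s'$ has the sign of $\partial_s\psi_1$ and $|s'|\asymp1$, the entry is $O(H^{-10})$. Such entries contribute $O(H^{-9})$ to the norm, so we may insert a weight restricting $s'$ to that range. Then $z=o(1)$, and the phase is
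\[
jH\big(cb\,s'u^as^{b-1}-s+o(1)\big).
\]
The bracket has a non-degenerate critical point in $s$, with critical value
\[
\frac{2-b}{b-1}\big(cb(b-1)s'u^a\big)^{1/(2-b)}+o(1).
\]
Note that $0<1/(2-b)<1$. By \eqref{eq:sp} we obtain a banded matrix with parameters $(K,|j|H/L,L)$. As $|j|H/L\le L^{(k-1)/2}$, the induction hypothesis applies.
\end{proof}

\subsection{First reductions}
Let $\delta_0$ be the constant of Proposition \ref{prop:det} for $\sigma=-1$ and $C=4$. Set
\[
\kappa=\delta_0/4,\qquad k_0=\lceil4/\kappa\rceil,\qquad\eta=2^{-k_0-3}\kappa.
\]
By \eqref{eq:afe} and the decay of $\hat\phi$, we have $\cI(x)\ll T^\eps(x^{-1/2}+x^{1/2}/T)$. So we may assume that $x\ge T^{2-\eta}$. Define
\[
D(y)=\frac1T\int\zeta(\tfrac12+it)^2y^{it}\phi\Big(\frac tT\Big)dt,\qquad\text{so that}\qquad
\cI(x)=\sum_{k,m}\frac{a(k)b(m)}{\sqrt{km}}D\Big(\frac x{km}\Big).
\]
For $y\ge1$ there are two expansions:
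\begin{align}
D(y)&=\sum_n\frac{d(n)}{\sqrt n}V\Big(\frac n{T^3}\Big)\hat\phi\Big(\frac T{2\pi}\log\frac ny\Big)+O(T^{-100}),\label{eq:D1}\\
D(y)&=\frac1{\sqrt T}\sum_n\frac{d(n)}{\sqrt n}\,W\Big(\frac{ny}{T^2}\Big)e(2\sqrt{ny})+O(T^{-100}),\label{eq:D2}
\end{align}
where $W$ is a weight. The first is \eqref{eq:afe}. For the second, apply the functional equation, Stirling's formula and the conjugate of \eqref{eq:afe}. The $n$th term then carries the factor $\exp(it\log(ny)-2it\log(t/2\pi e))$. It is negligible unless $ny\asymp T^2$, and in that case we apply \eqref{eq:sp} at $t=2\pi\sqrt{ny}$.

Restrict to $k\sim P\le T^\eta$ and $m\sim M\le T^{1-\vartheta}$, and put $N=x/PM\ge T^{1-2\eta}$. Estimating \eqref{eq:D2} trivially bounds this block by $T^\eps PM(T/x)^{1/2}+T^{-50}$. This is acceptable if $M\le T^{1/3}$, so we assume $M>T^{1/3}$.

Let $w$ be a weight equal to $1$ on $[1,2]$, and let
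\[
G(y)=w\Big(\frac yM\Big)\sum_{k\sim P}\frac{a(k)}{\sqrt k}D\Big(\frac x{ky}\Big).
\]
By Cauchy's inequality it suffices to prove $\sum_m|G(m)|^2\ll T^{-\vartheta/2+\eps}$. Apply \eqref{eq:sample} with $L=T/M$ and $J=\lfloor T^{\vartheta/2}\rfloor$, noting that $JM=o(T)$. The function $G'/L$ is a sum of two functions of the same form as $G$, with other weights $w$ and $\phi$. So it suffices to show, for arbitrary weights, that
\begin{equation}\label{eq:goal}
L\int|G(y)|^2e(jy)\,dy\ll\begin{cases}T^\eps&\text{if }j=0,\\T^{-\eta+\eps}&\text{if }0<|j|<J.\end{cases}
\end{equation}

\subsection{The term $j=0$}
By Plancherel's theorem for the Mellin transform and \eqref{eq:DI},
\[
L\int|G|^2\ll\frac{LM}{T^2}\int\Big|\zeta(\tfrac12+it)^2\sum_{k\sim P}\frac{a(k)}{k^{1/2+it}}\,\phi\Big(\frac tT\Big)\Big|^2dt\ll T^\eps.
\]

\subsection{The terms $j\ne0$}
Opening the square costs a factor $PT^\eps$. Thus \eqref{eq:goal} follows if, for all $k,k'\sim P$,
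\begin{equation}\label{eq:J}
\cJ:=L\int\Big|w\Big(\frac yM\Big)\Big|^2D\Big(\frac x{ky}\Big)\overline{D\Big(\frac x{k'y}\Big)}\,e(jy)\,dy\ll T^{-2\eta+\eps}.
\end{equation}

\noindent\textbf{First case: $N\le T^{1+\kappa}$.}
Insert \eqref{eq:D1} twice, with variables $n$ and $n'$. Put $y=(x/kn)e^{v/T}$ and $h=kn-k'n'$. Up to a negligible error we have $n,n'\asymp N$, $|v|\le T^\eta$ and $|h|\ll PNT^{\eta-1}\le T^{\kappa+2\eta}$. Then $\cJ$ is the sum over these $h$ of
\[
\sum_{kn-k'n'=h}\frac{d(n)d(n')}{\sqrt{nn'}}\,e\Big(\frac{jx}{kn}\Big)I_h(n),
\]
where
\[
I_h(n)=\int_{|v|\le T^\eta}\frac yM\Big|w\Big(\frac yM\Big)\Big|^2\hat\phi\Big(\frac v{2\pi}\Big)
\overline{\hat\phi\Big(\frac{v+T\log(1-h/kn)}{2\pi}\Big)}\,e\Big(\frac{jx}{kn}(e^{v/T}-1)\Big)dv.
\]
Since $Th/kn\ll T^\eta$ and $jx/kn\ll T$, we can write $I_h(n)/\sqrt{nn'}=g(n/N)/N$, where $g$ has fixed compact support in $(0,\infty)$ and $g^{(i)}\ll T^{i\eta}$.

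The phase $jx/kn$ equals $Xf(n/N)$ with $\sigma=-1$ and $|X|\asymp|j|M$. Hence $T^{1/3}\ll|X|\ll T$, while $T^{9/10}\le N\le T^{5/4}$. As $\kappa+2\eta\le\frac3{10}\delta_0$, Proposition \ref{prop:det} applies. It gives $\cJ\ll T^{\kappa+2\eta}N^{-\delta_0}\ll T^{-\kappa}$.

\medskip\noindent\textbf{Second case: $N>T^{1+\kappa}$.}
Insert \eqref{eq:D2} twice. Put $y=Mv$, $K=PT^2/N$ and $\lambda=2P/\sqrt{kk'}\asymp1$. Up to a negligible error,
\[
\cJ=\sum_{n,n'\asymp T^2/N}\frac{d(n)d(n')}{\sqrt{nn'}}\,\cK(k'n,kn'),
\]
where, for a weight $W_1$,
\[
\cK(r,r')=\int W_1\Big(\frac rK,\frac{r'}K,v\Big)\,e\Big(\lambda T\frac{\sqrt r-\sqrt{r'}}{\sqrt{Kv}}+jMv\Big)dv.
\]
Set $H=|j|MK/T=o(K)$, $u=r'/K$ and $s=\operatorname{sgn}(j)(r-r')/H$. Since $M>T^{1/3}$, the integral is negligible unless $s>0$ and $s\asymp1$. In that range the phase is
\[
jM\Big(\frac{\lambda s}{2\sqrt{uv}}+v+o(1)\Big),
\]
and the bracket has critical value $3(\lambda s/4\sqrt u)^{2/3}+o(1)$. By \eqref{eq:sp}, $\cK$ is banded with parameters $(K,H,T/K)$, up to a negligible error.

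Now $T/K\ge T^{\kappa/2}$, so $H\le T\le(T/K)^{k_0/2}$. Lemma \ref{lem:band} gives $\|\cK\|\ll T^{-2\eta}$. The two coefficient vectors have norm $O(T^\eps)$, and \eqref{eq:J} follows. This proves Proposition \ref{prop:fourier}. \qed

\section{Proof of Proposition \ref{prop:det} and Theorem \ref{thm:shift}}
Theorem \ref{thm:shift} follows from the case $p=q=1$ of the proposition, on taking for $g$ a smooth approximation to the indicator function of $[1,2]$.

We shall first choose a small $\kappa>0$, and then $\delta\le\kappa/2$ small in terms of $\kappa$. All constants in exponents $O(\kappa)$ are absolute. No derivative of $f$ vanishes, so the estimates of Kusmin--Landau and van der Corput \cite[Chapter 2]{GK} give the following. For each $\eps_0>0$ there is $c_0>0$ such that
\begin{equation}\label{eq:vdc}
\sum_{k\in I}e\Big(Xf\Big(\frac{k+\theta}U\Big)\Big)\ll U^{1-c_0}\qquad(U^{\eps_0}\le|X|\le U^{1/\eps_0}),
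\end{equation}
for any real $\theta$ and any interval $I$ on which $k+\theta\asymp U$.

\subsection{The case $h=0$}
Let $p'=p/(p,q)$ and $q'=q/(p,q)$, so that $n=q'k$ and $n'=p'k$. We have
\[
\sum_kd(p'k)d(q'k)k^{-s}=\zeta(s)^4\sum_l\lambda(l)l^{-s}.
\]
At a prime $\varpi$ with $\varpi^i\,\|\,p'q'$, the last series has Euler factor $1-\varpi^{-2s}+i(1-\varpi^{-s})^2$. Hence $\sum|\lambda(l)|l^{-2/3}\ll N^\eps$.

Write $k=lk_1k_2k_3k_4$. The terms with $l>\sqrt N$ contribute $O(N^{5/6+\eps})$. In the others the largest $k_i$ is $\gg N^{1/9}$. Applying \eqref{eq:vdc} and partial summation in that variable gives $O(N^{1+\delta-c_0/9+\eps})$, which is acceptable. From now on $h\ne0$.

\subsection{Unbalanced factorizations}
Write $d(n)=2\sum_{n_1n_2=n}V(n_1/n_2)$, and similarly for $d(n')$. Split the sum with the factors $V(n_1n_1'/N^{1-\kappa})$ and $1-V(n_1n_1'/N^{1-\kappa})$.

In the first part fix $n_1$ and $n_1'$. The conditions $n_1\mid n$ and $qn_1'\mid pn-h$, if compatible, define one residue class to a modulus $r$ with
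\[
\frac{n_1n_1'}{p\,(n_1,n_1')}\le r\le qn_1n_1'\ll N^{1-\kappa/2}.
\]
The smooth factors have total variation $O(N^\delta)$ in $n$. We apply \eqref{eq:vdc} with $U=N/r$ and sum over $n_1,n_1'$. The result is $O(N^{1+2\delta-c_0\kappa/2+\eps})$, with $c_0$ independent of $\delta$. This is acceptable for small $\delta$.

In the second part all four factors are $N^{1/2+O(\kappa)}$. Putting $\gamma=\mat abcd=\mat{pn_1}{qn_1'}{n_2'}{n_2}$, we are left with
\[
S=\sum_{\substack{\det\gamma=h\\p\mid a,\ q\mid b}}W(\gamma)\,e\Big(Xf\Big(\frac{ad}{pN}\Big)\Big).
\]
Here $W$ is smooth on $\mathbb R^4$, with derivatives of order $j$ bounded by $N^{-j(1/2-O(\kappa))}$. On its support $ad\asymp pN$, and all entries are positive and of size $N^{1/2+O(\kappa)}$. It suffices to prove $S\ll N^{1-\kappa}$.

\subsection{Factoring the matrix}
Let $R=\lfloor N^{1/4}\rfloor$. No fraction $u/v$ with $1\le v\le R$ lies in the closed interval between $a/c$ and $b/d$. Indeed, this would give $|va-uc|\le R|h|/d<1$, so $a/c=u/v$ and $c\le R\,(a,c)\le R|h|$, which is false.

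Thus $a/c$ and $b/d$ lie strictly between a unique pair of consecutive fractions $b_1/d_1<a_1/c_1$ with denominators at most $R$. Equivalently, there is a unique factorization
\[
\gamma=\gamma_1\gamma_2,\qquad\gamma_i=\mat{a_i}{b_i}{c_i}{d_i},
\]
in which $\gamma_1\in\mathrm{SL}_2(\mathbb Z)$ comes from such a pair and $\gamma_2$ has positive integer entries and determinant $h$.

We claim that, after discarding $O(N^{1-\kappa})$ terms, we may restrict all eight entries to a range $N^{1/4+O(\kappa)}$. As $c_1+d_1>R$, both fractions are within $1/R$ of $a/c=N^{O(\kappa)}$. So $a_1=c_1N^{O(\kappa)}$ and $b_1=d_1N^{O(\kappa)}$, and each pair $c_1,d_1$ comes from at most $N^{O(\kappa)}$ matrices $\gamma_1$. The bottom row of $\gamma$ shows that
\[
a_2,b_2\le N^{1/2+O(\kappa)}/c_1,\qquad c_2,d_2\le N^{1/2+O(\kappa)}/d_1.
\]
By the divisor bound, either diagonal of $\gamma_2$ determines it up to $N^\eps$ choices. Hence the number of terms with $\min(c_1,d_1)\le RN^{-C_1\kappa}$ is
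\[
\ll N^{1+O(\kappa)}\sum_{d_1\le RN^{-C_1\kappa}}\ \sum_{R-d_1<c_1\le R}\frac1{c_1d_1}\ll N^{1+O(\kappa)-C_1\kappa}.
\]
In the remaining terms the entries of $\gamma_2$ are at most $RN^{(C_1+O(1))\kappa}$. At most $N^{1+(C_1-C_2+O(1))\kappa}$ of these terms have an entry of $\gamma_2$ below $RN^{-C_2\kappa}$. Choosing large absolute constants $C_1$ and then $C_2$ proves the claim. The restrictions imposed concern $\gamma_1$ and $\gamma_2$ separately.

\subsection{The bilinear form}
Put $x=b_1/a_1$, $r=a_1c_1$, $y=a_2/c_2$ and $s=c_2d_2$. Then $d_1/c_1=x+1/r$ and $b_2/d_2=y-h/s$, so that
\[
ad=rs\,(x+y)\Big(x+y+\frac1r-\frac hs\Big).
\]
Split into dyadic ranges $x\sim x_0$, $r\sim r_0$, $y\sim y_0$, $s\sim s_0$, keeping only those that meet the support of $W$. Suppose $x_0\ge y_0$, the other case being symmetric. Then $r_0s_0x_0^2\asymp pN$. Define $u,v\in[0,1]^2$ by
\[
x=x_0(1+u_1),\quad r=r_0(1+u_2),\quad y=2x_0v_1,\quad s=s_0(1+v_2).
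\]
Up to an additive constant the phase is $\pm X'\psi(u,v)$, where $X'\asymp|X|$ and
\[
\psi=f\big((1+u_2)(1+v_2)z^2\big)+O(N^{-1/3}),\qquad z=1+u_1+2v_1.
\]
The error estimate also holds for each derivative.

Write $[t]_k=t(t-1)\cdots(t-k+1)$. The $k$th derivative of $z\mapsto f(\lambda z^2)$ is $2\lambda^\sigma[2\sigma-1]_{k-1}z^{2\sigma-k}$. Up to a factor of size $\asymp1$ and an error $o(1)$, the determinant in Proposition \ref{prop:bil} is therefore
\[
\det\big([2\sigma-1]_{i+j-1}\big)_{i,j\le n}
=\prod_{i\le n}[2\sigma-1]_i\cdot\det\big([2\sigma-1-i]_{j-1}\big)_{i,j\le n}.
\]
The last determinant is a non-zero Vandermonde determinant. The product is non-zero because $2\sigma$ is not a positive integer.

Splitting $\gamma_1$ and $\gamma_2$ into classes modulo $pq$ removes the conditions $p\mid a$ and $q\mid b$. Next, multiply $W(\gamma_1\gamma_2)$ by a smooth cutoff to a cube of side $N^{1/4+O(\kappa)}$ in the eight entries, and apply Fourier inversion. This separates $\gamma_1$ from $\gamma_2$. Both steps cost a factor $N^{O(\kappa)}$, and they leave sums
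\begin{equation}\label{eq:bil}
\sum_{\gamma_1}\sum_{\gamma_2}\xi_1(\gamma_1)\xi_2(\gamma_2)\,e\big(\pm X'\psi(u,v)\big),\qquad|\xi_1|,|\xi_2|\le1.
\end{equation}

It remains to check that the points $u$ and $v$ are spread. Completion and Weil's bound for Kloosterman sums give, for intervals $I,I'$ of length at most $m$,
\[
\#\{(l,l')\in I\times I':ll'\equiv h\ (\mathrm{mod}\ m)\}\ll h^2m^\eps\big(|I||I'|/m+\sqrt m\big).
\]
(One sorts the solutions by $(l,m)$, which divides $h$.) Confine $v$ to a square of side $\lambda\in[N^{-1/16},1]$, and fix $c_2$. Then $a_2$ and $d_2$ lie in intervals of length $\lambda N^{1/4+O(\kappa)}$, and $a_2d_2\equiv h\pmod{c_2}$. So the number of such $\gamma_2$ is
\[
\ll N^{1/4+O(\kappa)}\big(\lambda^2N^{1/4}+N^{1/8}\big)\ll\lambda^2N^{1/2+O(\kappa)}.
\]
The same bound holds for $\gamma_1$, on fixing $a_1$ and using $b_1c_1\equiv-1\pmod{a_1}$.

After division by $N^{1/2+O(\kappa)}$, the two measures in \eqref{eq:bil} are thus $X'^{-1/17C}$-spread. Proposition \ref{prop:bil} gives $S\ll N^{1+O(\kappa)-\delta_1/C}+N^{1-\kappa}$, where $\delta_1>0$ depends only on $C$. Choosing $\kappa$ small completes the proof. \qed

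\section{Proof of Proposition \ref{prop:bil}}
For $u\in\mathbb R^2$ let $\Gamma(u)=(u^{\mathbf i})_{1\le|\mathbf i|\le d}\in\mathbb R^D$ be the vector of non-constant monomials of degree at most $d$. For a positive measure $\mu$, let $\mu_s$ be the image of $\mu^{\otimes2s}$ under the map $\sum\pm\Gamma(u_j)$. In every such sum half of the signs are positive. The point of the next lemma is that the loss $X^E$ does not depend on $d$.

\begin{lemma}\label{lem:mv}
Fix $d\ge1$ and $0<\kappa<1$, and put $s=d^2D$ and $E=\lceil2/\kappa\rceil^2$. If $\mu\ge0$ is $X^{-\kappa}$-spread, then every cube of side $1/X$ has $\mu_s$-measure $O(X^{E-D})$.
\end{lemma}

\begin{proof}
The function $\Lambda(z)=\prod_{\mathbf i}\max(0,1-X|z_{\mathbf i}|)$ is the Fourier transform of a probability density $\Phi$. Put $F_\mu(\xi)=\int e(\xi\cdot\Gamma(u))\,d\mu(u)$ and $J_r(\mu)=\int|F_\mu|^{2r}\Phi$. For every $z_0$,
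\begin{equation}\label{eq:pd}
\int\Lambda(z+z_0)\,d\mu_r(z)\le J_r(\mu).
\end{equation}
So it suffices to bound $J_s(\mu)$.

Let $\rho=1/\lfloor X^{\kappa/2d}\rfloor$ and $t=dD$. Partition the unit square successively into squares of side $\rho,\rho^2,\dots,\rho^d$, and write $\mu^Q=\mu|_Q/\operatorname{area}(Q)$. Let $Q$ have side $\lambda=\rho^k$ with $0\le k<d$. Then $F_{\mu^Q}$ is the average of $F_{\mu^{Q'}}$ over the squares $Q'\subset Q$ of side $\rho\lambda$. By convexity, for one such $Q'$,
\[
J_{r+t}(\mu^Q)\le\int|F_{\mu^Q}|^{2t}|F_{\mu^{Q'}}|^{2r}\Phi
=\iint\Lambda\Big(\sum_{j\le2t}\pm\Gamma(u_j)+\sum_{j\le2r}\pm\Gamma(v_j)\Big),
\]
where the $u_j$ are integrated against $\mu^Q$ and the $v_j$ against $\mu^{Q'}$. For fixed $u_j$, the integral over the $v_j$ is at most $J_r(\mu^{Q'})$, by \eqref{eq:pd}.

Suppose that this integral is non-zero, and let $u_0$ be a corner of $Q'$. By the binomial theorem, the argument of $\Lambda$ remains $O(1/X)$ when $u_0$ is subtracted from all the points. So the points $w_j=(u_j-u_0)/\lambda\in[-1,1]^2$ satisfy
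\begin{equation}\label{eq:plate}
\sum_{j\le2t}\pm w_j^{\mathbf i}\ll\theta_{\mathbf i}:=\frac{\max((\rho\lambda)^{|\mathbf i|},1/X)}{\max(\lambda^{|\mathbf i|},1/X)}\qquad(1\le|\mathbf i|\le d).
\end{equation}
(If $\lambda^{|\mathbf i|}<1/X$, then $\theta_{\mathbf i}=1$ and the bound is trivial.) As $\theta_{\mathbf i}\ge\rho^d$, these bounds persist when the $w_j$ move by $O(\rho^d)$. Also $\lambda\rho^d\ge X^{-\kappa}$. So the measure of the set \eqref{eq:plate} is bounded by a constant times the Lebesgue measure of a set of the same form.

The latter is $O(\prod\theta_{\mathbf i})$, because the image of Lebesgue measure on $([-2,2]^2)^{2t}$ under $\sum\pm\Gamma(w_j)$ has bounded density. Indeed, its Fourier transform is integrable, by van der Corput's bound $\int_{[-2,2]^2}e(\xi\cdot\Gamma(w))\,dw\ll|\xi|^{-1/d}$ (see \cite[Proposition 2.1]{SW}).

We have shown that $J_{r+t}(\mu^Q)\ll J_r(\mu^{Q'})\prod\theta_{\mathbf i}$. Apply this $d$ times, starting from the unit square and ending with $J_0=1$. The product telescopes to
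\[
J_s(\mu)\ll\prod_{\mathbf i}\max(\rho^{d|\mathbf i|},1/X)\ll X^{E-D},
\]
since $\rho^d\asymp X^{-\kappa/2}$ and at most $E$ indices have $|\mathbf i|<2/\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bil}]
Put
\[
E=\lceil4/\kappa\rceil^2,\qquad n=4E+3,\qquad\tau=\frac1{n(n+1)},\qquad d=\frac2\tau,\qquad\omega=\frac1{\lfloor X^\tau\rfloor}.
\]
Cut both unit squares into squares of side $\omega$. Rescale each to the unit square, dividing its measure by its area. The original integral is an average of the rescaled ones. The rescaled measures, again called $\mu$ and $\nu$, are $X^{-\kappa/2}$-spread.

By Taylor's theorem, the rescaled phase is the sum of a function of $u$, a function of $v$, and
\[
\Gamma(u)\cdot M\Gamma(v)+O(1/X),\qquad
M_{\mathbf i\mathbf j}=X\omega^{|\mathbf i|+|\mathbf j|}\frac{\partial_u^{\mathbf i}\partial_v^{\mathbf j}\psi}{\mathbf i!\,\mathbf j!}\ll X\omega^2.
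\]
The derivatives are taken at the corners of the two squares. Let $M_0$ be the submatrix corresponding to $u_1^i$ and $v_1^j$ with $1\le i,j\le n$. By hypothesis,
\[
|\det M_0|\gg X^n\omega^{n(n+1)}\gg X^{n-1}.
\]

Absorb the functions of one variable into the measures, and let $S=\iint e(\Gamma(u)\cdot M\Gamma(v))\,d\mu\,d\nu$. With $s=d^2D$, two applications of H\"older's inequality give
\[
|S|^{2s}\ll\int|F_{|\mu|}(Mz)|\,d|\nu|_s(z),\qquad
|S|^{4s^2}\ll\iint e(w\cdot Mz)\,d|\mu|_s(w)\,d|\nu|_s(z).
\]
Convolve $|\mu|_s$ and $|\nu|_s$ with the uniform probability measure on $[0,1/X]^D$. This changes the last integral by $O(\omega^2)$. By Lemma \ref{lem:mv}, the new measures have densities $O(X^E)$, and their supports are bounded.

Fix all coordinates of $w$ and $z$ except those belonging to $M_0$. Plancherel's theorem in the remaining $n$ variables bounds the integral by
\[
X^{2E}|\det M_0|^{-1/2}\ll X^{2E-(n-1)/2}=X^{-1}.
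\]
Hence $|S|^{4s^2}\ll X^{-2\tau}$, and the proposition holds with $\delta=\tau/2s^2$.
\end{proof}

\end{document}
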